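\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\len}{length}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\bD}{\mathbf{D}}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Exact period and Sen's congruences]{Points of exact period and Sen's congruences in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

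\begin{abstract}
We prove Sen's congruences, and more generally Dold's, for the iterates of an endomorphism of a regular local ring with perfect residue field of positive characteristic. The ring may have any dimension and may be of mixed characteristic. The proof uses a finite locally free scheme of points of exact period $n$, which we construct for endomorphisms of smooth schemes of any relative dimension.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we show that the fixed point multiplicities of the iterates of an endomorphism of a regular local ring behave as if they counted the fixed points of the powers of a permutation. For wild automorphisms of a discrete valuation ring this is Sen's theorem \cite{Sen}, which implies the Hasse--Arf theorem. We prove it in every dimension, without assuming that the ring contains a field, or that the endomorphism is invertible or of finite order.

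The number whose divisibility is at stake is the length of a scheme of ``points of exact period $n$.'' On a curve, such a scheme is obtained by subtracting divisors. We construct it in higher dimension as well, and prove that it is flat in families.

\subsection{The problem of congruences for iterates}
Let $A$ be a Noetherian local ring and let $\sigma:A\to A$ be a local homomorphism that induces the identity on the residue field. Write $I_m$ for the ideal generated by the elements $\sigma^m(a)-a$ with $a\in A$, and put $i(m)=\len(A/I_m)$. If $i(n)$ is finite, then so is $i(m)$ for each $m\mid n$, and we may form
\[
i^*(n)=\sum_{m\mid n}\mu(n/m)\,i(m).
\]
If $i(m)$ were the number of fixed points of the $m$-th power of a permutation, then $i^*(n)$ would be the number of points lying in cycles of length $n$. So, for regular $A$, one asks whether
\begin{itemize}
\item $i^*(n)$ is non-negative, and
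\item $i^*(n)$ is divisible by $n$.
\end{itemize}
For $n=p^r$ the second property is Sen's congruence $i(p^r)\equiv i(p^{r-1}) \pmod{p^r}$.

\subsection{The problem of flat models}
Let $f$ be an endomorphism of a smooth separated $S$-scheme $X$, and let $P_m\subset X$ be the fixed scheme of $f^m$. Assume that $P_n$ is finite over $S$. The locus where the period is exactly $n$ is usually not closed in $P_n$, because a long cycle can collapse onto a short one. One would like a closed subscheme that contains this locus, is flat over $S$, and has rank $\sum\mu(n/m)\rk P_m$. Taking a Zariski closure does not obviously produce one, once the base has dimension at least two.

\subsection{Previous results}
Dold \cite{Dold} proved the divisibility for the fixed point indices of a continuous map, and so for germs of holomorphic maps. Lubin \cite{Lubin} reproved Sen's theorem for $k[[t]]$ by lifting $\sigma$ to characteristic zero and counting the periodic points of the lift. His method can be adapted to $k[[x_1,\dots,x_d]]$. It does not apply as it stands to a ring of mixed characteristic, which is not the special fiber of a lift.

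When $\sigma$ has finite order, the congruences are closely tied to Serre's conjecture on Artin characters \cite{Serre}; see subsection \ref{sub.Artin}. That conjecture was proved in dimension two in \cite{KSS,KS}, and in equal characteristic by Abe \cite{Abe}. These works concern finite groups and rely on $\ell$-adic ramification theory. We know of no earlier result for general endomorphisms in mixed characteristic and dimension at least two.

For the second problem, Silverman \cite{Sil} constructed the flat model for rational maps of $\mathbb P^1$, using that the $P_m$ are Cartier divisors. In higher dimension, Morton and Silverman \cite{MS} conjectured that, over a field, the zero-cycle $\sum\mu(n/m)[P_m]$ is effective. Hutz \cite{Hutz} proved this. His theorem concerns cycles, and does not give a subscheme or a flat family.

\subsection{Summary}
Our main result answers the first question.

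\begin{theorem}\label{thm.Sen}
Let $A$ be a regular local ring whose residue field is perfect of characteristic $p>0$. Let $\sigma$ be a local endomorphism of $A$ that induces the identity on the residue field, and suppose that $i(n)$ is finite. Then
\[
i^*(n)=\len\Bigl(A\big/\bigl(I_n:\textstyle\bigcap_{m\mid n,\ m<n}I_m\bigr)\Bigr),
\]
and this number is divisible by $n$.
\end{theorem}

For the second, let $\fb$ be the ideal of functions on $P_n$ that restrict to zero on $P_m$ for every proper divisor $m$ of $n$. We define $P_n^*\subset P_n$ to be the closed subscheme cut out by the annihilator of $\fb$.

\begin{theorem}\label{thm.Flat}
Let $f$ be an endomorphism of a smooth separated $S$-scheme such that $P_n$ is finite over $S$.
\begin{itemize}
\item The scheme $P_n^*$ is finite and locally free over $S$, and its formation commutes with arbitrary base change.
\item On each geometric fiber, the zero-cycle of $P_n^*$ is $\sum_{m\mid n}\mu(n/m)[P_m]$.
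\item If $P_n$ is \'etale over $S$, then $P_n^*$ is the open and closed subscheme of points of exact period $n$.
\end{itemize}
\end{theorem}

Here is the plan of the proof of Theorem \ref{thm.Sen}. We present the completion of $A$ as a hypersurface $W(k)[[x]]/(F)$, and approximate a lift of $\sigma$ by a polynomial map $f$. Then $i^*(n)$ is the valuation of the norm of $F$ from $P_n^*$. If $F$ were invariant under $f$, this norm would be an $n$-th power. In general only the ideal $(F)$ is invariant, and wild ramification stands in the way. The main step is to show that an invariant principal ideal on $P_n$ survives, up to a constant factor, in every one-parameter deformation of $f$. The obstructions are controlled by the coefficients of the characteristic polynomials of transfer operators. On the resulting two-dimensional base, the norm can be examined in codimension one, where there is no wild ramification. Neither Sen's theorem nor the Hasse--Arf theorem is used.

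\subsection{Applications}
Theorem \ref{thm.Flat} gives a finite flat Cohen--Macaulay model over $\Z$ for the space of endomorphisms of $\mathbb P^d$ with a marked point of period $n$ (Example \ref{ex.Pd}). Theorem \ref{thm.Sen}, applied to the divisors of $n$, produces a permutation of a finite set whose $m$-th power has exactly $i(m)$ fixed points for every $m\mid n$: take $i^*(m)/m$ cycles of length $m$.

\section{Review of monic polynomial maps}

Throughout this section $R$ is a commutative ring and $x=(x_1,\dots,x_d)$. We call $f=(f_1,\dots,f_d)\in R[x]^d$ \emph{monic of degree $q$} if $q\ge2$ and each $f_i-x_i^q$ has total degree less than $q$. For such an $f$ we put
\[
D_m=R[x]/(f^m(x)-x),
\]
where $f^m$ is the $m$-th iterate, and a vector stands for the list of its coordinates. The rule $\phi(a)=a\circ f$ defines an automorphism of $D_m$ with $\phi^m=1$. For $m\mid n$, the surjection $D_n\to D_m$ commutes with $\phi$.

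\subsection{A basis permuted by $\phi$}\label{sub.Basis}
Setting $y_j=f^j(x)$, we get the presentation
\begin{equation}\label{eq.Cyclic}
D_m=R[y_j : j\in\Z/m]\big/\bigl(f(y_j)-y_{j+1} : j\in \Z/m\bigr),\qquad \phi(y_j)=y_{j+1}.
\end{equation}
The leading forms of the $md$ equations are the $q$-th powers of the $md$ variables. These form a regular sequence, so the graded ring of $D_m$ for the filtration by degree in the $y_j$ is the quotient of the polynomial ring by these powers.

Let $E$ be the set of monomials in $x$ with all exponents at most $q-1$, and let $e_{\max}=(x_1\cdots x_d)^{q-1}$. It follows that the elements
\[
e_0(y_0)\,e_1(y_1)\cdots e_{m-1}(y_{m-1}),\qquad e_j\in E,
\]
form a basis of $D_m$, which we call the \emph{monomial basis}. It is permuted by $\phi$. Hence the module of invariants $D_m^\phi$ is a direct summand of $D_m$, with the orbit sums as a basis. For quadratic polynomials in one variable, this basis appears in Bousch's thesis \cite{Bousch}.

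Let $\rho_m:D_m\to R$ be the linear form that takes the coefficient of $\prod_je_{\max}(y_j)$.

\begin{lemma}\label{lem.Perfect}
We have $\rho_m\circ\phi=\rho_m$, and the pairing $(a,b)\mapsto\rho_m(ab)$ on $D_m$ is perfect.
\end{lemma}

\begin{proof}
The first statement is clear. For a basis monomial $b$, let $b'$ be the basis monomial with $bb'=\prod_je_{\max}(y_j)$ in the polynomial ring. Let $a$ be another basis monomial. If $\deg a<\deg b$, then $\rho_m(ab')=0$. If $\deg a=\deg b$, we may compute in the graded ring, and we find that $\rho_m(ab')$ is $1$ for $a=b$ and $0$ otherwise. So the matrix $(\rho_m(ab'))$ is unitriangular.
\end{proof}

\subsection{The form $\rho_m$ as a trace}\label{sub.Trace}
We need an algebraic version of the trace formula for transfer operators, in the tradition of Dwork \cite{Dwork} and Ruelle \cite{Ruelle}. It has a short direct proof over any ring.

Let $R[x]_{\le B}$ be the module of polynomials of degree at most $B$. Call an $R$-linear operator $T$ on $R[x]$ \emph{contracting} if there is a constant $c$ with $\deg T(g)\le\frac12\deg g+c$ for all $g$. Then $T$ maps $R[x]_{\le B}$ into $R[x]_{\le B-1}$ for all large $B$. So its trace on $R[x]_{\le B}$ is the same for all large $B$, and we denote it by $\tr T$. The operators $x_iT$ and $Tx_i$ are also contracting. They have the same trace, being the two composites of
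\[
T:R[x]_{\le B}\to R[x]_{\le B-1}\quad\text{and}\quad x_i:R[x]_{\le B-1}\to R[x]_{\le B}.
\]

The polynomials $e\,f_1^{\alpha_1}\cdots f_d^{\alpha_d}$ with $e\in E$ and $\alpha\in\Z_{\ge0}^d$ have as leading forms all the monomials, each exactly once. So they form a basis of $R[x]$ compatible with the degree filtration. Let $\psi$ be the linear operator that sends this basis element to $x^\alpha$ if $e=e_{\max}$, and to $0$ otherwise. Then
\begin{equation}\label{eq.Psi}
\psi(f_ig)=x_i\psi(g),\qquad \deg\psi(g)\le\frac{\deg g-d(q-1)}{q}.
\end{equation}
For $v\in R[x]$, define the contracting operator $L_v$ by $L_v(g)=\psi(vg)$.

\begin{lemma}\label{lem.Trace}
For $v_0,\dots,v_{m-1}\in R[x]$ we have
\[
\rho_m\bigl(v_0(y_0)\cdots v_{m-1}(y_{m-1})\bigr)=\tr\bigl(L_{v_{m-1}}\cdots L_{v_0}\bigr).
\]
\end{lemma}

\begin{proof}
The right side is multilinear, so it defines a linear form on $R[y_0,\dots,y_{m-1}]$. We have $L_{f_iv}=x_iL_v$ and $L_{x_iv}=L_vx_i$. Therefore multiplying $v_j$ by $f_i$ has the same effect on the trace as multiplying $v_{j+1}$ by $x_i$; for $j=m-1$ this uses $\tr(x_iT)=\tr(Tx_i)$. By \eqref{eq.Cyclic}, the linear form factors through $D_m$.

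We may thus assume that all $v_j$ lie in $E$. Then \eqref{eq.Psi} gives $\deg L_{v_j}(g)\le(\deg g)/q$. So the product of the $L_{v_j}$ lowers every positive degree and preserves the constants, and its trace is the scalar by which it acts on the constants. Since $L_e(1)=\psi(e)$, this scalar is $1$ if every $v_j$ equals $e_{\max}$, and $0$ otherwise.
\end{proof}

\subsection{Approximation by monic maps}
The next lemma reduces local questions to the monic case.

\begin{lemma}\label{lem.Approx}
Let $\Lambda$ be a field or a complete discrete valuation ring, and let $\fm$ be the maximal ideal of $\Lambda[[x]]$. Let $F,g_1,\dots,g_d\in\fm$, where $F=0$ is allowed, and suppose that $\fm^c\subset(F,g^n(x)-x)$. Then for each $q>\max(c,1)$ there is a monic $f\in\Lambda[x]^d$ of degree $q$ such that $f\equiv g\pmod{\fm^q}$ and
\[
(F,f^m(x)-x)=(F,g^m(x)-x)\quad\text{in }\Lambda[[x]],\text{ for all } m\mid n.
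\]
\end{lemma}

\begin{proof}
Let $f_i$ be the sum of $x_i^q$ and the terms of $g_i$ of degree less than $q$. Induction on $m$ gives $f^m\equiv g^m\pmod{\fm^q}$. For $m\mid n$, the ideal $\mathfrak a=(F,g^m(x)-x)$ contains $(F,g^n(x)-x)$, so $\fm^q\subset\fm\mathfrak a$. Now apply Nakayama's lemma.
\end{proof}

\section{Points of exact period $n$}

In this section we prove Theorem \ref{thm.Flat}. The statement is local on the base, so we take $S=\Spec R$.

\subsection{Definition of $P_n^*$}
Let $X$ and $f$ be as in the theorem, and for $m\mid n$ write $P_m=\Spec D_m$. For a monic map of affine space this agrees with the earlier notation. Where $X$ has relative dimension $d$, the scheme $P_m$ is locally cut out in $X$ by $d$ equations, and it has finite fibers. So it is a flat relative local complete intersection. In particular $D_m$ is locally free of finite rank over $R$, and $\Hom_R(D_m,R)$ is an invertible $D_m$-module.

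As in the introduction, we put
\[
\fb=\ker\Bigl(D_n\to\prod_{m\mid n,\ m<n}D_m\Bigr),\qquad J=\{a\in D_n: a\fb=0\},
\]
and we set $D_n^*=D_n/J$ and $P_n^*=\Spec D_n^*$.

\subsection{Inclusion--exclusion}
Order the prime divisors $\ell$ of $n$. Alternating sums of the restriction maps make
\begin{equation}\label{eq.Complex}
0\to\fb\to D_n\to\bigoplus_{\ell}D_{n/\ell}\to\bigoplus_{\ell<\ell'}D_{n/\ell\ell'}\to\cdots
\end{equation}
a bounded complex of $D_n$-modules.

\begin{lemma}\label{lem.Exact}
The complex \eqref{eq.Complex} is exact. The $R$-module $\fb$ is a direct summand of $D_n$, and its formation commutes with base change.
\end{lemma}

\begin{proof}
Let $C$ be the complex obtained by deleting $\fb$, with $D_n$ in degree $0$. Then $\fb=H^0(C)$. It is enough to show that every geometric fiber of $C$ is exact in positive degrees. Indeed, Nakayama's lemma and descending induction then show that each differential of $C$ maps onto the kernel of the next, and that all these kernels are direct summands compatible with base change. So let $R=k$ be an algebraically closed field.

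\medskip
{\bf Step 1} We reduce to the case of a monic map. The complex $C$ is the direct sum of its localizations at the points of $P_n$. At a point of exact period $r$, the localization of $D_m$ vanishes unless $r\mid m$. What remains is the localization of the complex attached to $g=f^r$ and $n/r$ at a fixed point of $g$. In formal coordinates at that point, its terms are sums of rings $k[[x]]/(g^m(x)-x)$ with $m\mid n/r$. By Lemma \ref{lem.Approx} with $F=0$, it is also a localization of the complex attached to a monic map.

\medskip
{\bf Step 2} Let $f$ be monic, and let $K(m)$ be the Koszul complex on the $md$ equations in \eqref{eq.Cyclic}. It is a resolution of $D_m$, which we place in cohomological degrees $\le0$. As a graded vector space,
\[
K(m)=\Sym(V_m)\otimes\textstyle\bigwedge(V_m),\qquad V_m=k[\Z/m]^{\oplus d}.
\]
For $m'\mid m$, reduction modulo $m'$ carries variables to variables and equations to equations. So it induces a map of complexes $K(m)\to K(m')$ lifting $D_m\to D_{m'}$. We obtain a bounded double complex
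\begin{equation}\label{eq.Double}
K(n)\to\bigoplus_\ell K(n/\ell)\to\bigoplus_{\ell<\ell'}K(n/\ell\ell')\to\cdots
\end{equation}
whose total complex is quasi-isomorphic to $C$.

\medskip
{\bf Step 3} Write $n=\prod\ell^{a_\ell}$, so that $k[\Z/n]=\bigotimes_\ell k[\Z/\ell^{a_\ell}]$. In each factor choose a basis that contains a basis of the kernel of the map to $k[\Z/\ell^{a_\ell-1}]$. Taking tensor products, we get a basis of $V_n$ with the following property. Each basis vector $b$ comes with a set $\Sigma(b)$ of prime divisors of $n$. For squarefree $e\mid n$, the vector $b$ maps to zero in $V_{n/e}$ if some prime of $\Sigma(b)$ divides $e$, and the other basis vectors map bijectively to a basis of $V_{n/e}$.

The monomials in this basis give a basis of $K(n)$ with the same property, the set attached to a monomial being the union of the sets attached to its factors. So, in each Koszul degree, \eqref{eq.Double} is a direct sum of complexes indexed by monomials $b$. The summand for $b$ is the tensor product of copies of $k\xrightarrow{1}k$, one for each prime divisor of $n$ outside $\Sigma(b)$. It is either acyclic or concentrated in the first column.

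Hence the total complex of \eqref{eq.Double} is quasi-isomorphic to a subcomplex of $K(n)$. It therefore has no cohomology in positive degrees, and the same holds for $C$.
\end{proof}

\subsection{Flatness and base change}\label{sub.Flat}
We pass from $\fb$ to its annihilator by duality, as in the theory of linkage \cite{PS}. Kottwitz and Wake \cite{KW} use the annihilator of the augmentation ideal in this way to remove the identity section from a finite flat group scheme.

Locally on $S$ we can choose a generator $\rho$ of the $D_n$-module $\Hom_R(D_n,R)$. The pairing $(a,b)\mapsto\rho(ab)$ is then perfect. Since $\fb$ is an ideal, $J$ is the orthogonal complement of $\fb$. Since $\fb$ is a direct summand, we get an isomorphism of $D_n$-modules
\begin{equation}\label{eq.Dual}
D_n^*\simeq\Hom_R(\fb,R).
\end{equation}
By Lemma \ref{lem.Exact}, $D_n^*$ is locally free and its formation commutes with base change. Over an algebraically closed field, we localize \eqref{eq.Complex} and \eqref{eq.Dual} at a point and count dimensions. This gives the second assertion of Theorem \ref{thm.Flat}.

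\subsection{The \'etale case}
Suppose that $P_n$ is \'etale over $S$. Each $P_m$ is flat and unramified over $S$, so it is open and closed in $P_n$. Thus $\fb$ is generated by the idempotent of the locus of exact period $n$, and $J$ by the complementary idempotent. This completes the proof of Theorem \ref{thm.Flat}.

\begin{example}\label{ex.Pd}
Let $S$ be the $\Z$-scheme of endomorphisms of $\mathbb P^d$ of degree $q\ge2$. It is open in a projective space over $\Z$. For the universal endomorphism, $P_n$ is finite over $S$, because the ample bundle $\cO(q^n-1)$ is trivial on its fibers. It is \'etale over the $q$-th power map in characteristic zero, and so over the generic point of $S$. Counting the periodic points of the power map shows that $P_m$ has rank $1+q^m+\dots+q^{dm}$.

By flatness, $P_n^*$ is the Zariski closure of the locus of exact period $n$ in the generic fiber. This closure is therefore finite and locally free over $S$, of rank $\sum_{m\mid n}\mu(n/m)(1+q^m+\dots+q^{dm})$. Since $S$ is regular, it is Cohen--Macaulay.
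\end{example}

\section{Semi-invariant elements of $D_n$}

In this section $f$ is a monic map of degree $q$ over an integral domain $R$. We call $G\in D_n$ \emph{semi-invariant} if it becomes a unit over the fraction field of $R$, and $\phi(G)=uG$ for some $u\in D_n^\times$. We write $\nu(G)\in R$ for the norm of $G$ from $D_n^*$ to $R$. By Theorem \ref{thm.Flat} it is compatible with base change, and by \eqref{eq.Dual} it is the determinant of $G$ acting on $\fb$.

\subsection{The \'etale and tame cases}

\begin{lemma}\label{lem.Tame}
Let $R$ be a discrete valuation ring, and assume that $D_n$ is \'etale over its fraction field. Assume also that $D_n$ is \'etale over $R$, or that $n$ is invertible in $R$. If $G$ is semi-invariant, then the valuation of $\nu(G)$ is divisible by $n$.
\end{lemma}

\begin{proof}
We may replace $R$ by its strict henselization. Then $D_n$ is a product of local rings, which are permuted by $\phi$. We claim that $wG$ is fixed by $\phi$ for some unit $w$.

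Let $D'$ be a local factor, let $r$ be the length of its orbit, and put $\tau=\phi^r$. It suffices to find a unit $w'$ of $D'$ such that $w'G\in D'$ is fixed by $\tau$. Indeed, we can then transport $w'G$ to the other factors in the orbit by the powers of $\phi$, and the results are unit multiples of $G$. If $D_n$ is \'etale, then $D'=R$ and we take $w'=1$.

Suppose that $n$ is invertible, and write $\tau(G)=u'G$ with $u'\in D_n^\times$. On $D_r$ the automorphism $\tau$ is trivial and $G$ is not a zero divisor, so $u'$ maps to $1$ in $D_r$. The residue field of $D'$ is purely inseparable over that of $R$, so $\tau$ acts trivially on it. This means that the closed point of $\Spec D'$ lies in $P_r$. Hence $u'$ is congruent to $1$ modulo the maximal ideal of $D'$. It follows that in $D'$ we have
\[
\frac rn\sum_{j=0}^{n/r-1}\tau^j(G)=w'G
\]
with $w'$ congruent to $1$. This proves the claim.

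Since $\nu(w)$ is a unit, we may now assume that $G$ is fixed by $\phi$. Over a separable closure of the fraction field, $\nu(G)$ is the product of the values of $G$ at the points of exact period $n$. It is therefore the $n$-th power of the product of the values of $G$ on the cycles of length $n$. The latter product is Galois invariant, so it lies in the fraction field.
\end{proof}

\subsection{Deforming a semi-invariant}
From now on $\cO$ is a complete discrete valuation ring with uniformizer $\varpi$, whose fraction field $K$ has characteristic zero. Let $\mathbf f$ be a monic map over $\cO[[z]]$ and let $f$ be its reduction modulo $z$. We write $\bD_m$ and $D_m$ for the corresponding algebras, and put $\widehat\bD_m=\bD_m\otimes_{\cO[[z]]}K[[z]]$.

\begin{lemma}\label{lem.Deform}
Let $G\in D_n$ be semi-invariant. Then there are an integer $c\ge0$ and a semi-invariant $\mathbf G\in\bD_n$ whose reduction modulo $z$ is $\varpi^cG$.
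\end{lemma}

\begin{proof}
Write $\phi(G)=uG$. For $r\ge1$ we will construct units $G_r\in\widehat\bD_n^\times$ and $u_r\in\bD_n^\times$ such that
\[
\phi(G_r)\equiv u_rG_r,\qquad G_{r+1}\equiv G_r,\qquad u_{r+1}\equiv u_r\pmod{z^r}.
\]
Thus $G_r$ may have denominators, while $u_r$ may not. For $G_1$ and $u_1$ we take any lifts of $G$ and $u$. Given $G_r$ and $u_r$, define $\epsilon\in D_n\otimes K$ by
\begin{equation}\label{eq.Eps}
u_r\equiv\frac{\phi(G_r)}{G_r}\,(1+z^r\epsilon)\pmod{z^{r+1}}.
\end{equation}
For $m\mid n$, the automorphism $\phi^m$ is trivial on $\widehat\bD_m$. Multiplying the first $m$ translates of \eqref{eq.Eps}, we find that
\begin{equation}\label{eq.Product}
\prod_{j=0}^{m-1}\phi^j(u_r)\equiv1+z^r\sum_{j=0}^{m-1}\phi^j(\epsilon)\pmod{z^{r+1}}\quad\text{in }\widehat\bD_m.
\end{equation}

\medskip
{\bf Step 1} We claim that $\rho_n(\epsilon a)\in\cO$ for all $a\in D_n^\phi$.

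By subsection \ref{sub.Basis}, we may assume that $a$ is the orbit sum of a basis monomial $\prod_je_j(y_j)$. Let $b$ be the length of the orbit, so that $e_j$ depends only on $j$ modulo $b$. For each divisor $s$ of $n/b$, put
\[
h_s=\prod_{j=0}^{bs-1}e_j(y_j)\in\bD_{bs},\qquad
\gamma_s=\rho_{bs}\Bigl(\epsilon\sum_{j=0}^{b-1}\phi^j(h_s)\Bigr)\in K,
\]
where $\gamma_s$ is computed in $D_{bs}\otimes K$. Then $\phi^b(h_s)=h_s$, and $\gamma_{n/b}=\rho_n(\epsilon a)$.

Lift $u_r$ to a polynomial $v\in\cO[[z]][x]$, so that $\phi^j(u_r)=v(y_j)$. With the notation of subsection \ref{sub.Trace}, applied to $\mathbf f$, put
\[
T=L_{e_{b-1}}\cdots L_{e_0},\qquad U=L_{ve_{b-1}}\cdots L_{ve_0}.
\]
By Lemma \ref{lem.Trace}, equation \eqref{eq.Product} and the $\phi$-invariance of $\rho_{bs}$, we have
\begin{equation}\label{eq.Ghost}
\tr U^s-\tr T^s=\rho_{bs}\Bigl(h_s\prod_{j=0}^{bs-1}\phi^j(u_r)\Bigr)-\rho_{bs}(h_s)\equiv s\,\gamma_s\,z^r\pmod{z^{r+1}}
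\end{equation}
in $K[[z]]$, for every $s\mid n/b$.

Choose $B$ so large that, for all $B'\ge B$, both $T$ and $U$ map the polynomials of degree at most $B'$ to polynomials of degree less than $B'$. Then the traces of all powers of $T$ and $U$ can be computed on the polynomials of degree at most $B$. These form a finite free $\cO[[z]]$-module. Taking determinants on it, we can write
\[
\frac{\det(1-tU)}{\det(1-tT)}=\prod_{s\ge1}(1-w_st^s),\qquad w_s\in\cO[[z]],
\]
as is possible for any power series in $t$ with constant term $1$. Logarithmic differentiation gives
\begin{equation}\label{eq.Witt}
\tr U^s-\tr T^s=\sum_{s'\mid s}s'\,w_{s'}^{s/s'}.
\end{equation}
We show by induction on the divisors $s$ of $n/b$ that $w_s\equiv\gamma_sz^r\pmod{z^{r+1}}$. For $s'<s$, the induction hypothesis shows that $w_{s'}^{s/s'}$ is divisible by $z^{2r}$, hence by $z^{r+1}$. So \eqref{eq.Ghost} and \eqref{eq.Witt} give $sw_s\equiv s\gamma_sz^r$, and $s$ can be cancelled because $K$ has characteristic zero. Thus $\gamma_s$ is a coefficient of $w_s$, and so lies in $\cO$. The case $s=n/b$ is the claim.

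\medskip
{\bf Step 2} Since $D_n^\phi$ is a direct summand of $D_n$, the linear form $a\mapsto\rho_n(\epsilon a)$ on $D_n^\phi$ extends to an $\cO$-valued linear form on $D_n$. By Lemma \ref{lem.Perfect}, there is therefore an $\epsilon_0\in D_n$ such that $\epsilon-\epsilon_0$ is orthogonal to $D_n^\phi$. The pairing is perfect and $\phi$-invariant, so the orthogonal complement of the invariants in $D_n\otimes K$ is the image of $\phi-1$. Hence
\[
\epsilon=\epsilon_0+\phi(\eta)-\eta\qquad\text{for some }\eta\in D_n\otimes K.
\]
Lift $\epsilon_0$ to $\bD_n$ and $\eta$ to $\widehat\bD_n$, and put
\[
u_{r+1}=u_r(1-z^r\epsilon_0),\qquad G_{r+1}=G_r(1+z^r\eta).
\]
By \eqref{eq.Eps} we have $\phi(G_{r+1})\equiv u_{r+1}G_{r+1}\pmod{z^{r+1}}$, which completes the induction on $r$.

\medskip
{\bf Step 3} Passing to the limit, we get $\mathbf u\in\bD_n^\times$ and a lift $\widehat G\in\widehat\bD_n$ of $G$ with $\phi(\widehat G)=\mathbf u\widehat G$. Let $M$ be the kernel of the $\cO[[z]]$-linear operator $\phi-\mathbf u$ on $\bD_n$. The ring $K[[z]]$ is the completed local ring of $\cO[[z]]$ at the prime $(z)$, so it is flat over $\cO[[z]]$. Therefore $\widehat G\in M\otimes K[[z]]$.

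Reducing modulo $z$, we see that $G$ is a $K$-linear combination of reductions of elements of $M$. So, for some $c\ge 0$, the element $\varpi^cG$ is the reduction of some $\mathbf G\in M$. The norm of $\mathbf G$ from $\bD_n$ is non-zero, since it is non-zero modulo $z$. Hence $\mathbf G$ is semi-invariant.
\end{proof}

\subsection{The general case}

\begin{proposition}\label{prop.Norm}
Let $f$ be a monic map of degree $q$ over $\cO$, and assume that $q^n-1$ is a unit of $\cO$. If $G\in D_n$ is semi-invariant, then the valuation of $\nu(G)$ is divisible by $n$.
\end{proposition}

\begin{proof}
Consider the monic map with coordinates $\mathbf f_i=(1-z)f_i+zx_i^q$. It is defined over $\cO[z]$, so the discriminant of $\bD_n$ in the monomial basis is a polynomial in $z$. At $z=1$ the periodic scheme is given by $x_i^{q^n}=x_i$, and is \'etale over $\cO$. So the discriminant is non-zero modulo $\varpi$. Hence $\bD_n$ is \'etale over the local ring of $\cO[[z]]$ at $(\varpi)$, and in particular over the fraction field. The rank of $D_n^*$ is then the number of points of exact period $n$ in the geometric generic fiber, so it is divisible by $n$.

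Choose $\mathbf G$ and $c$ as in Lemma \ref{lem.Deform}. At each height one prime of $\cO[[z]]$ other than $(\varpi)$, the integer $n$ is invertible. So Lemma \ref{lem.Tame} applies at every height one prime, and all the valuations of $\nu(\mathbf G)$ are divisible by $n$. Since $\cO[[z]]$ is factorial, $\nu(\mathbf G)$ is a unit times an $n$-th power. Setting $z=0$, we find that
\[
\varpi^{\,c\rk D_n^*}\,\nu(G)
\]
is a unit times an $n$-th power in $\cO$. The proposition follows.
\end{proof}

\section{Congruences for endomorphisms of local rings}

We keep the ring $\cO$, and return to the notation $I_m$, $i(m)$, $i^*(n)$ of the introduction.

\subsection{Hypersurfaces}
Regularity will be used only to present the ring by one equation. So we first prove a more general statement.

\begin{theorem}\label{thm.Hyp}
Let $A=\cO[[x_1,\dots,x_d]]/(F)$, with $F$ in the maximal ideal. Let $\sigma$ be a local $\cO$-algebra endomorphism of $A$ such that $i(n)$ is finite. Then the conclusions of Theorem \ref{thm.Sen} hold for $A$ and $\sigma$.
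\end{theorem}

\begin{proof}
Let $\fm$ be the maximal ideal of $\cO[[x]]$, and lift $\sigma(x_i)$ to $g_i\in\fm$. Then $F\circ g\in(F)$, and the inverse image of $I_m$ in $\cO[[x]]$ is $(F,g^m(x)-x)$. Apply Lemma \ref{lem.Approx} with a large $q$, which we take divisible by the residue characteristic if that is positive. We get a monic map $f$ over $\cO$ such that $q^n-1$ is a unit and
\begin{equation}\label{eq.AIm}
A/I_m=\cO[[x]]/(F,f^m(x)-x)\qquad\text{for all } m\mid n.
\end{equation}
Moreover $F\circ f-F\circ g$ lies in $\fm^q$, which is contained in $(F,f^n(x)-x)$. Therefore
\begin{equation}\label{eq.Stable}
F\circ f\in(F,f^n(x)-x).
\end{equation}

The finite $\cO$-algebra $D_m$ is a product of local rings. Its factor at the maximal ideal $(\varpi,x)$ is $\cO[[x]]/(f^m(x)-x)$, and $\phi$ preserves this factor. Let $G\in D_n$ be equal to $F$ in this factor and to $1$ in all the others. By \eqref{eq.AIm} we have $D_m/GD_m=A/I_m$. These modules have finite length, so $G$ is a unit in $D_n\otimes K$. By \eqref{eq.Stable} we have $\phi(GD_n)\subset GD_n$, and equality holds because $\phi$ has finite order. So $G$ is semi-invariant.

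Multiplication by $G$ is injective on every term of the exact complex \eqref{eq.Complex}. Its quotient by $G$, namely
\[
0\to\fb/G\fb\to A/I_n\to\bigoplus_\ell A/I_{n/\ell}\to\bigoplus_{\ell<\ell'}A/I_{n/\ell\ell'}\to\cdots,
\]
is therefore exact as well. Lengths over $A$ and over $\cO$ agree. Hence
\[
i^*(n)=\len(\fb/G\fb)=\len\Bigl(\bigl(\textstyle\bigcap_{m\mid n,\ m<n}I_m\bigr)\big/I_n\Bigr).
\]
The Artinian ring $A/I_n$ is a complete intersection, so the length of any of its ideals equals the colength of the annihilator. This gives the formula for $i^*(n)$. Finally, the length of $\fb/G\fb$ is the valuation of $\nu(G)$, which is divisible by $n$ by Proposition \ref{prop.Norm}.
\end{proof}

\subsection{Regular local rings}
We can now prove Theorem \ref{thm.Sen}. Completing $A$ does not change the rings $A/I_m$ for $m\mid n$, so we may assume that $A$ is complete. Let $k$ be its residue field and put $\cO=W(k)$. Since $k$ is perfect, there is a unique local homomorphism $\cO\to A$ inducing the identity on $k$. By uniqueness, $\sigma$ is $\cO$-linear.

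A regular system of parameters gives a surjection $\cO[[x_1,\dots,x_d]]\to A$ with $d=\dim A$. Its kernel is a height one prime of a regular local ring, so it is principal. Theorem \ref{thm.Hyp} now applies. \qed

\begin{remark}
The same proof works for any residue field, provided that $\sigma$ is linear over a coefficient ring of the completion. One takes for $\cO$ a Cohen ring, or $k[[\varpi]]$ if $k$ has characteristic zero. Some hypothesis of this kind is needed. Let $p$ be odd, let $A=\F_p(s)[[t]]$, and define $\sigma(t)=-t$ and $\sigma(s)=s+t^2$. Then $i(1)=1$ and $i(2)=2$.
\end{remark}

\subsection{Comparison with Artin characters}\label{sub.Artin}
In the setting of Theorem \ref{thm.Sen}, suppose that $\sigma$ generates a group $\Gamma$ of finite order $N$, and that $i(m)$ is finite for $0<m<N$. Serre's function $a_\Gamma$ is defined by $a_\Gamma(\sigma^m)=-i(m)$ for $0<m<N$, together with the condition that it be orthogonal to the trivial character \cite{Serre}. For $m\mid N$, let $r_m$ be the permutation character of $\Gamma/\langle\sigma^m\rangle$. Since $i(m)$ depends only on $\gcd(m,N)$, we have
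\[
a_\Gamma=\sum_{m\mid N,\ m<N}\frac{i^*(m)}{m}\,(r_N-r_m).
\]
Indeed, the two sides agree away from the identity by M\"obius inversion, and both are orthogonal to the trivial character. By Theorem \ref{thm.Sen}, the coefficients are non-negative integers. So $a_\Gamma$ is the character of a representation of $\Gamma$ over $\Q$. When $A$ has dimension one, this is the Hasse--Arf theorem for totally ramified cyclic extensions.

\begin{thebibliography}{KSS88}

\bibitem[Abe24]{Abe}
T.~Abe, \emph{On the Serre conjecture for Artin characters in the geometric case}, preprint, 2024.

\bibitem[Bou92]{Bousch}
T.~Bousch, \emph{Sur quelques probl\`emes de dynamique holomorphe}, th\`ese, Universit\'e Paris-Sud, Orsay, 1992.

\bibitem[Dol83]{Dold}
A.~Dold, \emph{Fixed point indices of iterated maps}, Invent. Math. \textbf{74} (1983), 419--435.

\bibitem[Dwo60]{Dwork}
B.~Dwork, \emph{On the rationality of the zeta function of an algebraic variety}, Amer. J. Math. \textbf{82} (1960), 631--648.

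\bibitem[Hut10]{Hutz}
B.~Hutz, \emph{Dynatomic cycles for morphisms of projective varieties}, New York J. Math. \textbf{16} (2010), 125--159.

\bibitem[KSS88]{KSS}
K.~Kato, S.~Saito and T.~Saito, \emph{Artin characters for algebraic surfaces}, Amer. J. Math. \textbf{110} (1988), 49--75.

\bibitem[KS13]{KS}
K.~Kato and T.~Saito, \emph{Ramification theory for varieties over a local field}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{117} (2013), 1--178.

\bibitem[KW17]{KW}
R.~Kottwitz and P.~Wake, \emph{Primitive elements for $p$-divisible groups}, Res. Number Theory \textbf{3} (2017); arXiv:1510.02814.

\bibitem[Lub95]{Lubin}
J.~Lubin, \emph{Sen's theorem on iteration of power series}, Proc. Amer. Math. Soc. \textbf{123} (1995), 63--66.

\bibitem[MS95]{MS}
P.~Morton and J.~H. Silverman, \emph{Periodic points, multiplicities, and dynamical units}, J. Reine Angew. Math. \textbf{461} (1995), 81--122.

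\bibitem[PS74]{PS}
C.~Peskine and L.~Szpiro, \emph{Liaison des vari\'et\'es alg\'ebriques. I}, Invent. Math. \textbf{26} (1974), 271--302.

\bibitem[Rue76]{Ruelle}
D.~Ruelle, \emph{Zeta-functions for expanding maps and Anosov flows}, Invent. Math. \textbf{34} (1976), 231--242.

\bibitem[Sen69]{Sen}
S.~Sen, \emph{On automorphisms of local fields}, Ann. of Math. (2) \textbf{90} (1969), 33--46.

\bibitem[Ser60]{Serre}
J.-P. Serre, \emph{Sur la rationalit\'e des repr\'esentations d'Artin}, Ann. of Math. (2) \textbf{72} (1960), 405--420.

\bibitem[Sil98]{Sil}
J.~H. Silverman, \emph{The space of rational maps on $\mathbb P^1$}, Duke Math. J. \textbf{94} (1998), 41--77.

\end{thebibliography}

\end{document}
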